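\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Res}{Res}

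\title{Regularity of $p$-adic analytic connections in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An analytic integrable connection on a $p$-adic algebraic variety need not be algebraic: it can have essential singularities at infinity, and its exponents can be Liouville numbers. We prove that neither phenomenon originates in codimension two. Every integrable connection on the smooth locus of a normal rigid space extends coherently, and it has regular singularities with rational exponents on any resolution. No Frobenius structure, and no condition on radii of convergence or on exponents, is assumed. More generally, we prove rigid analytic versions of Deligne's regularity criterion and of Kashiwara's quasi-unipotence theorem. As an application, Deligne's existence theorem holds over $\C_p$ for every smooth variety having a normal compactification with boundary of codimension at least two.
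\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Motivation}

Let $U$ be a smooth complex variety. By Deligne's existence theorem \cite{Del70}, every holomorphic integrable connection on $U^{\an}$ comes from a unique algebraic connection with regular singularities. The behaviour at infinity is governed by codimension one. Indeed, regularity can be tested along the boundary divisors of any \emph{normal} compactification \cite{Del70,And07}, and by a theorem of Kashiwara \cite{Kas81} so can the rationality of the exponents.

Over a $p$-adic field the existence theorem is false, cf.\ \cite[Ch.~4, Remark 6.8.3]{AB01} and the introduction of \cite{DLLZ23}. There are two reasons. First, essential singularities cannot be removed: if $f$ is an entire function which is not a polynomial, then $d+f\,dx$ is not algebraic. Second, there are small divisors. Even when the radii of convergence are maximal, a connection on a punctured disc need not have a normal form, because its exponents may differ by $p$-adic Liouville numbers.

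The known positive results use additional structure. The case of finite monodromy is L\"utkebohmert's Riemann existence theorem \cite{Lut93}. Diao, Lan, Liu and Zhu \cite{DLLZ23} treat the connections attached to de Rham local systems. The $p$-adic Fuchs theorem of Christol--Mebkhout and Dwork \cite{CM97,Dwo97}, and its versions in several variables and in families \cite{Gac99,Ked07,Shi10,Wan22,Wan25}, yield logarithmic extensions when the radii and the exponents are controlled along \emph{every} component of a normal crossings boundary. In the other direction, the criteria of Deligne and Kashiwara can be transported to a $p$-adic field only after the connection is known to be meromorphic.

This leaves the problem of whether the two pathologies can appear along an exceptional divisor when they are absent in codimension one. To our knowledge this was open already for the punctured neighbourhood of a normal surface singularity. We show that they cannot.

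The cone over a curve illustrates the difficulty. Let $Z$ be the exceptional curve of its resolution. If a connection on the punctured cone has a logarithmic model along $Z$, then a generalized eigenbundle of the residue, of rank $m$ and eigenvalue $\alpha$, has degree $-m\alpha Z^2$. Hence $\alpha$ is rational. But the Fuchs theorem provides the logarithmic model only if the exponents are already known to have non-Liouville differences. We break this circle by constructing the eigenbundles approximately. For each $n$ we construct them with norms at most $p^{O(n)}$ and with errors smaller than every $p^{-Cn}$. This is accurate enough for the residue theorem, which then gives enough congruences on the exponents to determine them.

\subsection*{Overview of the paper}

Let $K$ be a complete algebraically closed extension of $\Q_p$. A \emph{connection} is a vector bundle with an integrable connection. We fix a $\Q$-subspace $\Lambda\subset K$ which contains $\Q$ and contains no $p$-adic Liouville number, for example $\Q$ or $\overline{\Q}$. Our main result is the following.

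\begin{theorem}\label{TheoMain}
Let $X$ be a normal rigid space over $K$ and let $Z\subset X$ be Zariski closed of codimension $\geq 2$, with $X\setminus Z$ smooth. Let $D_0\subset X\setminus Z$ be a smooth divisor, possibly empty, such that $Z\cup D_0$ is Zariski closed in $X$, and put $U=X\setminus(Z\cup D_0)$. Let $E$ be a connection on $U$ which extends to a logarithmic connection on $(X\setminus Z,D_0)$ with exponents in $\Lambda$.

Then for every morphism $f\colon Y\to X$ such that $Y$ is smooth and $D=f^{-1}(X\setminus U)$ is a strict normal crossings divisor, $f^*E$ extends to a logarithmic connection on $(Y,D)$ with exponents in $\Lambda$.
\end{theorem}

When $D_0$ is empty there is no hypothesis on $E$, and we can take $\Lambda=\Q$.

\begin{corollary}\label{CoroLocal}
Let $X$ be a normal rigid space over $K$ and let $j\colon U\to X$ be a smooth Zariski open subspace with complement of codimension $\geq 2$. For every connection $E$ on $U$ the sheaf $j_*E$ is coherent. Moreover, $E$ has a logarithmic extension with rational exponents on every log resolution of $(X,X\setminus U)$ which is an isomorphism over $U$.
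\end{corollary}

\begin{corollary}\label{CoroGlobal}
Let $U$ be a smooth variety over $K$ which is open in a normal proper variety, with complement of codimension $\geq 2$. Then analytification is an equivalence from connections on $U$ to connections on $U^{\an}$, and all of them are regular. If $K=\C_p$, a field isomorphism $\C_p\cong\C$ therefore identifies the rigid analytic connections on $U^{\an}$ with the finite dimensional complex representations of $\pi_1(U(\C))$.
\end{corollary}

Corollary \ref{CoroGlobal} applies to the smooth locus of any normal proper variety. It also applies to Shimura varieties of neat level whose Baily--Borel boundary has codimension $\geq 2$, such as Hilbert and Siegel modular varieties of dimension $>1$.

\subsubsection*{\S\ref{SecAnnuli} Connections on annuli}
We recall the theory in one variable. We then describe the connections on a punctured disc on which $x\partial_x$ has bounded spectral norm, and construct a functional calculus for $x\partial_x$ in families.

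\subsubsection*{\S\ref{SecBounded} Boundedness near a plane curve singularity}
The essential case is that of a logarithmic connection along a plane curve, defined away from the origin (Theorem \ref{TheoPlane}). Here we exclude essential and irregular singularities along the exceptional divisors. The proof combines an inequality coming from integrability with a maximum principle on the tree of the curve.

\subsubsection*{\S\ref{SecExponents} Exponents near a plane curve singularity}
We construct the approximate eigenbundles and show that their exponents solve a Dirichlet problem on a finite graph. This excludes Liouville exponents.

\subsubsection*{\S\ref{SecGlobal} Logarithmic extensions}
We reduce Theorem \ref{TheoMain} to the plane case by slicing and finite projection, as Andr\'e does for Deligne's criterion in \cite{And07}, and we deduce the corollaries.

\subsection*{Notations and conventions}

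We normalize $|p|=1/p$. Field extensions are complete valued extensions, and points of rigid spaces are Berkovich points, with completed residue fields $\cH(\cdot)$. We write $\D$ for the closed unit disc and $A(I)$ for the annulus $|x|\in I$. A radius $\rho$ also denotes the corresponding Gauss point. If $\eta$ is a point of $V$, then $(\eta,\rho)\in V\times A(I)$ is the Gauss point of radius $\rho$ over $\cH(\eta)$.

A logarithmic connection is always locally free, and its \emph{exponents} are the eigenvalues of its residues. A vector field and its action on a connection are denoted by the same letter, and $\xi=x\partial_x$. Let $\partial$ be a vector field acting on $\cH(P)$ with norm $\leq 1$. We write $|\partial|_P$ for the maximum of $1$ and the spectral norm of $\partial$ on $E\otimes\cH(P)$. If $e_1,\dots,e_m$ generate $E$, the Leibniz rule gives
\begin{equation}\label{eqSpectral}
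\log|\partial|_P=\lim_{k\to\infty}\frac1k\max_{i\leq k,\ j\leq m}\log|\partial^ie_j|_P .
\end{equation}
Thus $\log|\partial|_P$ inherits the convexity and the maximum principle satisfied by $\log|f|$ for analytic $f$. We refer to \cite{BR10} for potential theory on the line.

A number $a\in\Z_p\setminus\Z$ is \emph{Liouville} if there is $C$ such that, for infinitely many $n$, it is congruent modulo $p^n$ to an integer in $[-Cn,Cn]$. Congruences modulo $p^n$ in $K$ are taken modulo $p^n\cO_K$.

\section{Connections on annuli}\label{SecAnnuli}

In this section $L$ is an extension of $K$, $I\subset(0,\infty)$ is an open interval, and $M$ is a connection of rank $r$ on $A_L(I)$. For a closed interval $J\subset I$ we let $M(J)$ be the Banach space of sections over $A_L(J)$. We write $x^\lambda$ for the rank one connection with $\xi(1)=\lambda$.

\subsection{Recollections}

Let $0<R_1(\rho)\leq\dots\leq R_r(\rho)\leq 1$ be the intrinsic subsidiary radii of $M$ at $\rho$, see \cite[Ch.~9]{Ked22}. They are invariant under extension of $L$, and the radii of an extension of two connections are the union of their radii. Since $x^k\partial_x^k/k!=\binom{\xi}{k}$, we have $R_1(\rho)\geq 1/(p|\xi|_\rho)$.

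We call $M$ \emph{Robba} if all its radii are $1$. In that case each $\zeta\in\mu_{p^\infty}$ acts on $M$ by $\zeta^\xi=\sum_k(\zeta-1)^k\binom{\xi}{k}$, semilinearly over $x\mapsto\zeta x$. We use the following results of Christol, Clark, Dwork, Kedlaya, Mebkhout and Robba.

\begin{theorem}\label{TheoRecall}
\leavevmode
\begin{enumerate}
\item The functions $s\mapsto-\sum_{j\leq i}\log R_j(e^{-s})$ are continuous, convex and piecewise affine, with slopes in $\frac1{r!}\Z$.
\item If the radii of $M$ are constant, then $M$ is the direct sum of a Robba connection and a connection with all radii $<1$. The same decomposition holds for any differential module over $\cH(\rho)$.
\item If $M$ is Robba, the norm of $\binom{\xi}{k}$ on $M(J)$ is $O(k^{r-1})$.
\item If $M$ is Robba, it has an \emph{exponent} $(a_1,\dots,a_r)\in\Z_p^r$ on $J$. This means that there is $C$ such that for each $n\geq1$ there are $u_1,\dots,u_r\in M(J)$ with
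\[
\zeta^\xi u_j=\zeta^{a_j}u_j\ \ (\zeta\in\mu_{p^n}),\qquad \|u_j\|\leq p^{Cn},\qquad |u_1\wedge\dots\wedge u_r|_\rho\geq1\ \ (\rho\in J).
\]
\item Suppose that $M$ is Robba and has an exponent with non-Liouville differences on some $J$ of positive length. Then $M$ has a basis on $A_L(I)$ in which $\xi$ acts by a constant matrix with eigenvalues $a_1,\dots,a_r$.
\item Consider a logarithmic connection on $(\D_L,0)$ such that no difference of two exponents is a Liouville number or a nonzero integer. Then it has a basis near $0$ in which $\xi$ acts by a constant matrix.
\end{enumerate}
\end{theorem}

\begin{proof}
See \cite{Ked22}: Theorem 11.3.2 for (1), Theorems 12.4.2 and 10.6.2 for (2), Chapter 18 for the Dwork--Robba bound (3), Theorems 13.5.5 and 13.6.1 for (4) and (5), and Theorem 13.2.2 for (6).
\end{proof}

\begin{definition}
A connection on a punctured disc is \emph{$\Lambda$-regular} if, after extending scalars and shrinking the disc, it has a basis in which $\xi$ acts by a constant matrix with eigenvalues in $\Lambda$.
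\end{definition}

\begin{remark}\label{RemRegular}
For $a\in\Lambda\setminus\Z$ the operator $\xi+a$ is bijective on the functions on an open annulus, because $a$ is not Liouville. Hence a connection is $\Lambda$-regular if and only if it becomes an iterated extension of connections $x^a$ with $a\in\Lambda$. It follows that the notion does not depend on the coordinate, and that it is stable under subquotients and under pullback and pushforward along $x\mapsto x^N$. In particular it can be checked after such a pullback. By shearing and Theorem \ref{TheoRecall}(6), a logarithmic connection with exponents in $\Lambda$ is $\Lambda$-regular.
\end{remark}

\subsection{Bounded connections on the punctured disc}

The next proposition is in the spirit of the decomposition theorems of Kedlaya \cite{Ked15} and Azzouz \cite{Azz24}. We include a proof because we need a uniform radius.

\begin{proposition}\label{PropBounded}
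Suppose that $I=(0,1)$ and that $|\xi|_\rho\leq B$ for all $\rho$. Put $\delta=(pB)^{-r\cdot r!}$.
\begin{enumerate}
\item There is a finite extension $L'/L$ over which $M|_{A(0,\delta)}=\bigoplus_\lambda x^\lambda\otimes M_\lambda$, where the $\lambda\in L'$ are distinct modulo $\Z_p$ and the $M_\lambda$ are nonzero and Robba.
\item Suppose that a continuous derivation $\partial$ of $L$ with kernel $K$ acts on $M$ and commutes with $\xi$. Then every $\lambda$ lies in $K$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\lambda$ lie in an extension of $L$, with $|\lambda|\leq B$. For $x^{-\lambda}\otimes M$, the functions of Theorem \ref{TheoRecall}(1) are convex on $(0,\infty)$ and take values in $[0,r\log(pB)]$. So they are non-increasing, with slope $\leq-1/r!$ until they become constant. Hence the radii of $x^{-\lambda}\otimes M$ are constant on $(0,\delta)$. By continuity the same holds for its direct summands.

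We now work on $A(0,\delta)$. Let $N\neq0$ be a direct summand of $M$ over an extension $L_1$. We claim that for some $\lambda$ in a further extension, $x^{-\lambda}\otimes N$ has a nonzero Robba summand.

Fix a closed interval $J$ and let $\mathcal A$ be the Banach algebra of bounded $L_1$-linear operators on $N(J)$. The spectrum of $\xi$ is nonempty \cite[Theorem 7.1.2]{Ber90}. That is, there are an extension $L_2/L_1$ and $\lambda\in L_2$, necessarily with $|\lambda|\leq B$, such that $\xi-\lambda$ is not invertible in $\mathcal A\widehat\otimes L_2$.

Suppose that all radii of $x^{-\lambda}\otimes N$ are $<1$. By Theorem \ref{TheoRecall}(2), every extension of the trivial connection by $x^{-\lambda}\otimes N$ splits, both on the open annulus and over each $\cH(\rho)$. The first fact shows that $\xi-\lambda$ has dense image in $N_{L_2}(J)$. The second shows that it is bijective, hence bounded below, at the two ends of $J$. So $\xi-\lambda$ is invertible on $N_{L_2}(J)$.

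The inverse lies in $\mathcal A\widehat\otimes L_2$, which embeds isometrically in the operators on $N_{L_2}(J)$. To see this, write $\xi(x^me)=x^m(m+G)e$ for $e$ in a basis of $N(J)$. Define $\xi_n$ by replacing $m$ in the bracket by its least residue modulo $p^n$. Then $\xi_n\to\xi$, and $\xi_n$ is linear over the functions of $x^{p^n}$, over which $N(J)$ is finite free. Thus $(\xi_n-\lambda)^{-1}\in\mathcal A\widehat\otimes L_2$ for large $n$, and these operators converge to $(\xi-\lambda)^{-1}$. This contradiction proves the claim.

By induction on the rank we obtain the decomposition over some extension of $L$. Its projectors are central idempotents in the algebra of horizontal endomorphisms. This algebra is finite dimensional and commutes with scalar extension, so the projectors are defined over a finite extension $L'$. The determinant of the summand $x^\lambda\otimes M_\lambda$ is given on $A_{L'}(J)$ by $\xi+g$, for a function $g$ with constant term $g_0\in L'$. Applying Theorem \ref{TheoRecall}(5) to $\det M_\lambda$ gives $g_0\in\rk(M_\lambda)\lambda+\Z_p$. Hence $\lambda\in L'$, which proves (1).

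In (2), $\partial$ extends to $L'$ and induces a derivation of the algebra of $\xi$-horizontal endomorphisms. Any derivation kills central idempotents, so $\partial$ preserves each summand. If it acts on the determinant by $\partial+h$, then $\partial g=\xi h$, and therefore $\partial g_0=0$. The constants of $L'$ are algebraic over $K$, so $g_0\in K$.
\end{proof}

\begin{corollary}\label{CoroUniform}
In the situation of Proposition \ref{PropBounded}, suppose that $M$ is $\Lambda$-regular. Then after scalar extension it has a basis on all of $A(0,\delta)$ in which $\xi$ acts by a constant matrix with eigenvalues in $\Lambda$.
\end{corollary}

\begin{proof}
Near $0$ the connection $M_\lambda$ has a constant matrix with eigenvalues in $(\Lambda-\lambda)\cap\Z_p$. These eigenvalues form an exponent, so Theorem \ref{TheoRecall}(5) applies.
\end{proof}

\subsection{Functional calculus in families}

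Let $S\subset K$ be finite. We say that $M$ is \emph{of type $S$} if after scalar extension it is a direct sum of connections $x^\lambda\otimes M_\lambda$ with $\lambda\in S$ and $M_\lambda$ Robba. Let $\Sigma_n\subset\mathbb A^1_K$ be the finite union of the closed discs of radius $p^{-n}$ centered on $S+\Z_p$. We let $\one_{a,n}\in\cO(\Sigma_n)$ be the characteristic function of the disc containing $a$.

\begin{lemma}\label{LemCalculus}
Let $V$ be a reduced affinoid space and let $E$ be a vector bundle of rank $r$ on $V\times A(I)$ with an $\cO_V$-linear connection. Suppose that the fibres $E_\eta$ over the Shilov points $\eta$ of $V$ are of type $S$. Then for each closed $J\subset I$, evaluation of polynomials at $\xi$ extends to a continuous homomorphism
\[
\cO(\Sigma_n)\to\End_{\cO(V)}\big(E(V\times A(J))\big),\qquad \varphi\mapsto\varphi(\xi),
\]
of norm $O(p^{rn})$. It satisfies $\varphi(\xi)\,x=x\,\varphi(\xi+1)$.
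\end{lemma}

\begin{proof}
Polynomials are dense in $\cO(\Sigma_n)$, so it is enough to bound $\varphi(\xi)$ for a polynomial $\varphi$ of norm $\leq1$. By the maximum principle we can do this on each $E_\eta$, and hence on each $x^\lambda\otimes M_\lambda$. By Amice's theorem \cite{Ami64} we have $\varphi(\lambda+T)=\sum_k\varphi_k\binom Tk$ with $|\varphi_k|\leq|\lfloor k/p^n\rfloor!|$. Now use Theorem \ref{TheoRecall}(3) and the estimate $\sup_kk^{r-1}|\lfloor k/p^n\rfloor!|=O(p^{(r-1)n})$.
\end{proof}

In these terms, the first condition in Theorem \ref{TheoRecall}(4) says that $\one_{a_j,n}(\xi)u_j=u_j$.

\section{Boundedness near a plane curve singularity}\label{SecBounded}

This section and the next one are devoted to the plane case of the main theorem.

\subsection{The tree of the curve}

\begin{theorem}\label{TheoPlane}
Let $\Delta\subset\D^2$ be a curve which is smooth outside the origin and does not contain the line $y=0$. Let $E$ be a logarithmic connection on $(\D^2\setminus0,\Delta\setminus0)$ with exponents in $\Lambda$. Then the restriction of $E$ to the line $y=0$ is $\Lambda$-regular at the origin.
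\end{theorem}

Let $r$ be the rank of $E$. We begin with some reductions, during which we shrink the polydisc freely.

The data involve only countably many elements of $K$, so we may assume that $|K^\times|$ is countable. By Puiseux's theorem and Remark \ref{RemRegular}, after a pullback along $x\mapsto x^N$ we may assume that $\Delta$ is contained in the union of $x=0$ and of distinct branches $y=\phi_j(x)$ with $\phi_j(0)=0$. We include among them the branch $\phi_0=0$, along which $E$ has no pole.

Let $\bar\phi_j$ be truncations of the $\phi_j$ of high order. The substitution
\[
y\longmapsto y+\sum_j(\phi_j-\bar\phi_j)\prod_{i\neq j}\frac{y-\bar\phi_i}{\bar\phi_j-\bar\phi_i}
\]
is an automorphism of the germ which carries the graph of $\bar\phi_j$ to that of $\phi_j$. So we may assume that the $\phi_j$ are polynomials, of degree less than some $d\geq1$.

\begin{construction}
A \emph{vertex} $v$ of depth $k\in\{0,\dots,d\}$ is a pair $(k,\phi_v)$, where $\phi_v$ is the truncation modulo $x^k$ of some $\phi_j$. Truncation makes the vertices into a rooted tree whose leaves are the branches. We write $v^-$ for the parent of $v$. Put
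\[
z_v=(y-\phi_v)/x^k,
\]
and let $\xi_v=x\partial_x$ and $\theta_v=z_v\partial_{z_v}$, computed in the coordinates $(x,z_v)$. The children $v'$ of $v$ are indexed by a finite set $C_v\subset K$, in such a way that $xz_{v'}=z_v-c$ with $c\in C_v$. If $v$ is not the root, then
\begin{equation}\label{eqXi}
\xi_v=\xi_{v^-}+\theta_v .
\end{equation}

Fix $R_0\in|K^\times|$ so large that $E$ is defined for $0<\max(|x|,|y|)\leq1/R_0$, the elements of each $C_v$ have norm $<R_0$, and their mutual distances are $>1/R_0$. For $R>R_0$ put
\[
W_v(R)=\{|z_v|\leq R,\ \ |z_v-c|\geq1/R\ \text{ for all }c\in C_v\}.
\]
For the root we use $W_v(R)=\{1/R\leq|y|\leq1/R_0\}$ instead.

Each vertex $v$ other than the root gives two \emph{marked points}, which depend on a large parameter $s$. They are the Gauss points
\[
P_v(s):\ |x|=e^{-s},\ |z_v|=R_0,\qquad\qquad P_v^-(s):\ |x|=e^{-s},\ |xz_v|=1/R_0 .
\]
We say that $P_v$ \emph{belongs to} $v$ and that $P_v^-$ \emph{belongs to} $v^-$. Thus the $z_v$-coordinate of a marked point belonging to $v$ does not depend on $s$.

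For large $s$ the affinoid
\[
\mathcal W_v(s)=W_v(e^s/R_0)\times\{|x|=e^{-s}\}
\]
meets no branch, except the branch $z_v=0$ if $v$ is a leaf. In all cases $\xi_v$ acts on $E$ over $\mathcal W_v(s)$. If $v$ is not the root, the Shilov boundary of $\mathcal W_v(s)$ consists of $P_v^-(s)$ and of the points $P_{v'}(s)$ for the children $v'$ of $v$. For the root it consists of the two marked points given by its unique child.
\end{construction}

\subsection{A maximum principle}

We first show that if the spectral norm in one direction grows as $x\to0$, then integrability forces $\xi$ to be almost as large.

\begin{lemma}\label{LemIntegrability}
Let $E$ be a connection of rank $r$ on $\{|w|=\sigma\}\times A(I)$, and let $\theta=w\partial_w$. Write $|\cdot|_s$ for norms at the Gauss point with $|x|=e^{-s}$. Consider the convex function $\Psi(s)=\log\max(|\xi|_s,|\theta|_s)$, with right derivative $\Psi'$. If $\Psi(s)>r\log2$ and $\Psi'(s)>0$, then
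\[
\log|\xi|_s\geq\Psi(s)-\log^+\!\big(2^rr\,\Psi'(s)\big).
\]
\end{lemma}

\begin{proof}
We may assume that $\mu:=|\theta|_s>|\xi|_s$. Put $a=\frac32|\xi|_s$ and $b=\frac32\mu$. Then
\[
f\mapsto\sup_{i,j}|\xi^i\theta^jf|_s/(a^ib^j)
\]
is a norm on the fibre of $E$ at the Gauss point. It is compatible with the absolute value of the residue field, by the Leibniz rule. For this norm $\xi$ and $\theta$ have operator norms $\leq a$ and $\leq b$. Choose an almost orthonormal basis consisting of meromorphic sections. The matrices $G_\xi,G_\theta$ of $\xi,\theta$ in this basis satisfy
\[
|G_\xi|_s<2|\xi|_s,\qquad \mu\leq|G_\theta|_s<2\mu .
\]

Let $g_1,\dots,g_r$ be the coefficients of the characteristic polynomial of $G_\theta$. Then $\nu=\max_j|g_j|_s^{1/j}$ is the spectral radius of $G_\theta$. Put $t=\max(\nu,|G_\theta|_s^{(r-1)/r})$ and consider the norm $\max_{i<r}|G_\theta^if|_s/t^i$ on column vectors. For it, $G_\theta$ has norm $\leq t$ by Cayley--Hamilton, and the entrywise derivation has norm $\leq(|G_\theta|_s/t)^{r-1}\leq t$. Hence $\mu\leq t$.

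Since $\mu>2^r$, we have $|G_\theta|_s^{(r-1)/r}<\mu$. Therefore $t=\nu>|G_\theta|_s^{(r-1)/r}$. The entrywise derivation then has norm $<\nu$, which gives $|\theta|_s=\nu$. The strict inequalities persist near $s$, so that $\Psi=\max_j\frac1j\log|g_j|$ near $s$.

Choose $j$ realizing this maximum just to the right of $s$. There $g_j$ is a Laurent series in $x$ with dominant term in $x^{-m}$, where $m=j\Psi'(s)$ is a positive integer. So
\[
|\xi g_j|_s\geq|m|\,|g_j|_s\geq\mu^j/(r\Psi'(s)).
\]
On the other hand, integrability says that $\xi(G_\theta)=\theta(G_\xi)+[G_\theta,G_\xi]$. The coefficient $g_j$ is a conjugation invariant polynomial of degree $j$ in the entries of $G_\theta$, so its differential kills the commutator. Thus
\[
|\xi g_j|_s\leq|G_\theta|_s^{j-1}|G_\xi|_s\leq2^r\mu^{j-1}|\xi|_s .
\]
Comparing the two estimates proves the lemma.
\end{proof}

We return to the connection of Theorem \ref{TheoPlane}. For $P=P_v$ or $P=P_v^-$, let $\Psi_P(s)$ be the value of $\log\max(|\xi_v|,|\theta_v|)$ at $P(s)$. By \eqref{eqXi} we can replace $\xi_v$ by $\xi_{v^-}$ in this definition.

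\begin{proposition}\label{PropMax}
The functions $\Psi_P(s)$ are bounded as $s\to\infty$.
\end{proposition}

\begin{proof}
Let $h_v$ be the maximum of the $\Psi_P$ with $P$ belonging to $v$, and let $h=\max_vh_v$. For the root, $h_v$ is bounded because $E$ is logarithmic along $x=0$.

Let $v$ be another vertex and let $P$ belong to $v$. For an analytic function $f$ on $\mathcal W_v(s)$, the number $\log|f|_{P(s)}$ is at most the average of $\log|f|$ over the Shilov boundary with respect to harmonic measure. The skeleton of $W_v(e^s/R_0)$ consists of a fixed finite tree containing $P$, together with $1+\#C_v$ legs of length $s+O(1)$. So the harmonic measure of $P_v^-(s)$ tends to $1/(1+\#C_v)$. By \eqref{eqSpectral} there is a constant $t\in(0,1)$ such that, for large $s$,
\begin{equation}\label{eqTwoConstants}
\log|\xi_v|_{P(s)}\leq t\,h_{v^-}(s)+(1-t)\,h(s).
\end{equation}

Suppose that some $\Psi_P$ is unbounded, and let $\Phi$ be the sum of the unbounded ones. These are convex, so they tend to infinity and have positive derivative for large $s$. Lemma \ref{LemIntegrability} and \eqref{eqTwoConstants} give
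\[
h_v\leq t\,h_{v^-}+(1-t)\,h+O(1+\log^+\Phi').
\]
By induction on the depth $k$ of $v$ we get $h_v\leq(1-t^k)h+O(1+\log^+\Phi')$. Hence $h$, and with it $\Phi$, is $O(1+\log^+\Phi')$. So there is $\epsilon>0$ with $\Phi'\geq e^{\epsilon\Phi}$ for all large $s$. The positive function $e^{-\epsilon\Phi}$ then has derivative $\leq-\epsilon$ on a half line, which is absurd.
\end{proof}

\begin{corollary}\label{CoroType}
For every sufficiently large $R\in|K^\times|$ there are $\delta_R>R^{-5/4}$ and a finite set $S\subset K$ such that the following hold for every vertex $v$, with respect to $\xi_v$.
\begin{enumerate}
\item On $A(0,\delta_R)$, the fibre of $E$ over any $K$-point of $W_v(R)$ is a direct sum of connections $x^\lambda\otimes M_\lambda$ with $\lambda\in K$ and $M_\lambda$ Robba.
\item On $A(0,\delta_R)$, the fibres of $E$ over the Shilov points of $W_v(R)$ are of type $S$.
\end{enumerate}
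\end{corollary}

\begin{proof}
By Proposition \ref{PropMax} and the maximum principle on $\mathcal W_v(s)$, there is a constant $B$, independent of $R$, such that $|\xi_v|_{(\eta,\rho)}\leq B$ for all $\eta\in W_v(R)$ and $\rho\leq1/(R_0R)$. Rescale $x$ and apply Proposition \ref{PropBounded}. For a Shilov point $\eta$ we use part (2) of that proposition with the derivation $\partial_{z_v}$ of $\cH(\eta)$. We obtain $\delta_R=\delta/(R_0R)$, which exceeds $R^{-5/4}$ for large $R$.
\end{proof}

\section{Exponents near a plane curve singularity}\label{SecExponents}

It remains to control the exponents of the fibres in Corollary \ref{CoroType}. We do this in a ring of sequences, in the style of Robinson's asymptotic fields \cite{LR75}, where approximate identities become exact.

\subsection{Asymptotic sections}

Fix a non-principal ultrafilter $\mathfrak u$ on the positive integers. Until \S\ref{SubsecProofPlane}, statements about sequences indexed by $n$ are meant for $\mathfrak u$-almost all $n$, and we often omit the index.

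\begin{definition}
A sequence $(f_n)$ in a Banach space $\mathcal B$ is \emph{moderate} if $\|f_n\|\leq p^{Cn}$ for some $C$. It is \emph{negligible} if $\|f_n\|\leq p^{-Cn}$ for every $C$. We let $\mathcal B^\sharp$ be the quotient of the moderate sequences by the negligible ones.

For a vector bundle $E$ on a space $\Omega$ we define $E^\sharp(\Omega)$ in the same way, imposing the conditions on every affinoid subdomain. We let $\Z^\sharp\subset K^\sharp$ be the subgroup given by sequences of integers of archimedean size $O(n)$.
\end{definition}

For a valued field $L$, the ring $L^\sharp$ is the residue field of a valuation ring of the ultrapower of $L$. In particular $K^\sharp$ is an algebraically closed field of characteristic zero. Vector fields act on $E^\sharp(\Omega)$ if $E$ is a connection.

\begin{lemma}\label{LemIdentity}
Let $\Omega=W\times A(I)$, where $I$ is open and $W$ is an open disc with finitely many closed discs removed. Let $f$ be a moderate sequence of sections of a vector bundle on $\Omega$.
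\begin{enumerate}
\item If $f$ is negligible at one point $(\eta,\rho)$ with $\eta$ of type $2$ or $3$, then $f$ is negligible. In particular $\cO^\sharp(\Omega)$ is a domain.
\item Suppose that $W$ is an annulus and that $f$ is a non-negligible sequence of functions. Then at any Gauss point the dominant monomials of $f_n$ have exponents $O(n)$.
\item Suppose that $f$ is a sequence of functions and that $d_n/n\to\infty$. Then the sum of the terms of $f_n$ of degree in $x$ outside $[-d_n,d_n]$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $\frac1n\log|f_n|$ are bounded above on each affinoid subdomain. They are convex in $\log\rho$ and subharmonic in $\eta$. If they tend to $-\infty$ at one point $(\eta,\rho)$, the two constants theorem in each variable shows that they do so at all such points. This gives (1), as these points compute the sup norms on an exhaustion of $\Omega$.

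In (2) these functions are convex in the logarithms of both radii, and by (1) they are bounded below at the given point. So their slopes there are bounded. Part (3) follows from the Cauchy estimates on a slightly larger annulus.
\end{proof}

\subsection{Approximate eigenbundles}

Let $M=\bigoplus_\lambda x^\lambda\otimes M_\lambda$ be a connection of rank $r$ on $A_K(I)$, with $M_\lambda$ Robba. Fix a closed interval $J\subset I$ and a nonempty open interval $I'$ whose closure lies in the interior of $J$. Adding $\lambda$ to an exponent of $M_\lambda$ on $J$, we obtain numbers $a_1,\dots,a_r\in K$ which do not depend on $\mathfrak u$.

The next lemma is the part of Dwork's proof of the Fuchs theorem \cite{Dwo97} that needs no Diophantine condition. It is analogous to Eliasson's almost reducibility \cite{Eli92}.

\begin{lemma}\label{LemFibre}
On a neighbourhood of the closure of $A(I')$ there is a moderate sequence of bases $u_1,\dots,u_r$ of $M$ with moderate dual bases, and a partition of $\{1,\dots,r\}$ into \emph{blocks} $b$, with numbers $a_b\in\{a_1,\dots,a_r\}$ and $\alpha_b\in K^\sharp$, such that the following hold.
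\begin{enumerate}
\item We have $\one_{a_b,n}(\xi)u_j=u_j$ for $j\in b$. Each $a_i$ is congruent modulo $p^n$ to some $a_b$ plus an integer $O(n)$. Two different numbers $a_b\neq a_{b'}$ are not related in this way.
\item In $M^\sharp$ the matrix of $\xi$ is constant and block diagonal. The block $b$ has the single eigenvalue $\alpha_b$, and the pairs $(a_b,\alpha_b)$ are distinct.
\item We have $\alpha_b\equiv a_b\pmod{p^n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with the sections $u_j$ of Theorem \ref{TheoRecall}(4). Their determinant has norm between $1$ and $p^{O(n)}$ at every $\rho\in J$, so it has $O(n)$ zeros on a smaller annulus. Its set of zeros is stable under $\mu_{p^n}$, so there are none on that annulus. Thus the $u_j$ form a basis there, and the dual basis is moderate.

Call $i$ and $j$ equivalent if $a_i-a_j$ is congruent modulo $p^n$ to an integer $O(n)$. After multiplying the $u_j$ by monomials of degree $O(n)$, we may assume that all $u_j$ in one class are fixed by the same projector $\one_{a,n}(\xi)$, where $a$ is one of the $a_i$ in the class.

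Suppose that $u_j$ is fixed by $\one_{a,n}(\xi)$ and $u_i$ by $\one_{a',n}(\xi)$. Then $x^mu_i$ can occur in $\xi u_j$ only if $a'+m\equiv a\pmod{p^n}$. By Lemma \ref{LemIdentity}(3), on a smaller annulus the entries of $\xi$ between different classes are negligible, and those inside a class are constant up to negligible terms. A constant change of basis over $K^\sharp$ inside each class now gives (1) and (2).

For (3), let $u\neq0$ be an eigenvector in the block $b$. If $|\alpha_b-a_b|>p^{-n}$, then $\varphi=(T-\alpha_b)^{-1}\one_{a_b,n}$ has norm $\leq p^n$. By Lemma \ref{LemCalculus} the sequence $u=\varphi(\xi)(\xi-\alpha_b)u$ would then be negligible, which is a contradiction.
\end{proof}

We now spread the blocks from one fibre to a whole family. Let $V\subset\mathbb A^1_K$ be a closed disc with finitely many open discs removed, with coordinate $z$. We assume that its interior $W$ is connected, and put $\Omega=W\times A(I')$. Let $E$ be a connection on $V\times A(I)$, possibly with a logarithmic pole along $z=0$, whose fibres over the Shilov points are of type $S$. Let $z_0\in W(K)$ be a point which is not a pole, and suppose that the fibre over $z_0$ is the connection $M$ above. We enlarge $S$ so that $M$ is also of type $S$.

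\begin{proposition}\label{PropBlocks}
There are horizontal orthogonal idempotents $\varepsilon_b\in\End(E)^\sharp(\Omega)$ with sum $1$ and with $\tr\varepsilon_b=\#b$. For $j\in b$ there are sections $\hat u_j\in\varepsilon_bE^\sharp(\Omega)$ such that
\[
(\xi-\alpha_b)^r\hat u_j=0,\qquad \hat u_1\wedge\dots\wedge\hat u_r\neq0 .
\]
\end{proposition}

\begin{proof}
By Lemma \ref{LemFibre}(1) there are integers $d_n$ with $d_n/n\to\infty$ such that the numbers $a+m$, for $a\in\{a_b\}$ and $-d_n\leq m\leq d_n$, are pairwise incongruent modulo $p^n$. Consider the span of the blocks $b'$ with $a_{b'}=a_b$. Choose $Q_b\in K^\sharp[T]$ such that $Q_b(\xi)$ acts on this span as the projector onto the block $b$. Put
\[
\psi_b(T)=\one_{a_b,n}(T)\,Q_b(T),\qquad \varphi_b(T)=\sum_{m=-d_n}^{d_n}\psi_b(T-m).
\]
By Lemma \ref{LemCalculus}, $\psi_b(\xi)$ and $\varphi_b(\xi)$ are moderate sequences of $\cO(V)$-linear operators.

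We work over a closed annulus slightly larger than $A(I')$. Write the identity of $E$ as a finite sum $\sum_ie_i^\vee\otimes e_i$. By the open mapping theorem we can lift the $u_j$ to moderate sequences of sections $\tilde u_j$ of $E$. Define
\[
\varepsilon_b=\sum_ie_i^\vee\otimes\varphi_b(\xi)e_i,\qquad \hat u_j=\psi_b(\xi)\tilde u_j\quad(j\in b).
\]

Over a small disc $V_0$ around $z_0$, which does not depend on $n$, the Taylor series of the connection in the variable $z$ converges. It identifies $E$ with the pullback of $M$, compatibly with $\xi$. Let $f=\sum_mf_m(z)x^m$ be a moderate sequence of functions over $V_0$. By Lemma \ref{LemIdentity}(3) we can discard its terms with $m\notin[-d_n,d_n]$. Using Lemma \ref{LemFibre} and the relation $\varphi(\xi)x=x\varphi(\xi+1)$, we find in $E^\sharp(V_0\times A(I'))$ that
\[
\varphi_b(\xi)(fu_j)=\begin{cases}fu_j&j\in b,\\0&j\notin b,\end{cases}
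\qquad\qquad
\psi_b(\xi)(fu_j)=\begin{cases}f_0(z)u_j&j\in b,\\0&j\notin b.\end{cases}
\]
So over $V_0$ the operator $\varepsilon_b$ is the projector onto the block $b$. Likewise $\hat u_j$ is a combination of the $u_i$ with $i\in b$, with coefficients depending only on $z$, and it equals $u_j$ at $z_0$.

Therefore $\hat u_1\wedge\dots\wedge\hat u_r\neq0$, and all the asserted identities hold over $V_0$. Each of them says that a certain moderate sequence of sections on $\Omega$ is negligible. By Lemma \ref{LemIdentity}(1) they hold on $\Omega$.
\end{proof}

\subsection{The residue formula}

We apply this to the connection of Theorem \ref{TheoPlane}. The following choices do not depend on $\mathfrak u$.

First choose $y_0\in K$ with $0<|y_0|<1/R_0$. Near $x=0$ the fibre $y=y_0$ has a basis in which $\xi$ is constant with eigenvalues in $\Lambda$. Then choose $R$ as in Corollary \ref{CoroType}, so large that this basis converges over
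\[
I=(R^{-7/4},R^{-5/4}),
\]
and such that $R^{1/4}>R_0$ and $|y_0|>1/R$. Choose $I'\subset J\subset I$ as above.

For each vertex $v$ choose a $K$-point $z_0$ in the interior of $W_v(R)$ which is not a pole. For the root we take $y_0$, and for the leaf of the branch $\phi_0=0$ we take $z_0=0$.

Let $\Omega_v$ be the product of the interior of $W_v(R)$ with $A(I')$. Proposition \ref{PropBlocks} gives \emph{blocks at $v$}, with idempotents $\varepsilon_b$ on $\Omega_v$ and numbers $\alpha_b\in K^\sharp$. At the root we start Lemma \ref{LemFibre} from a Jordan basis of the constant matrix. Thus, modulo $\Z^\sharp$, the $\alpha_b$ at the root lie in a fixed finite subset of $\Lambda$.

\begin{proposition}\label{PropHarmonic}
For blocks $b,b'$ at adjacent vertices there are integers $m_{bb'}=m_{b'b}\geq0$ with the following properties.
\begin{enumerate}
\item If $b$ is a block at $v$ and $v'$ is adjacent to $v$, then $\sum_{b'\text{ at }v'}m_{bb'}=\#b$.
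\item If $b$ is a block at a vertex $v$ other than the root, then
\begin{equation}\label{eqHarmonic}
\sum_{b'}m_{bb'}(\alpha_b-\alpha_{b'})=\beta_b\qquad\text{in }K^\sharp/\Z^\sharp .
\end{equation}
Here $\beta_b=0$ if $v$ is not a leaf. If $v$ is a leaf, $\beta_b$ is a sum of $\#b$ exponents of $E$ along the corresponding branch.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1. Residues.}
Since $|K^\times|$ is countable, we can choose $\rho\in I'$ and $\sigma\in(R^{-1},R^{-3/4})$ which are multiplicatively independent modulo $|K^\times|$. Let $v$ be a vertex other than the root. The polyannulus
\[
\Omega_v^-=\{|x|\in I',\ R^{-1}<|xz_v|<R^{-3/4}\}
\]
lies in $\Omega_v\cap\Omega_{v^-}$. Let $Q_v$ be its Gauss point with $|x|=\rho$ and $|xz_v|=\sigma$. The field $\cH(Q_v)$ consists of convergent Laurent series in $x$ and $z_v$, so it has a bounded constant term map.

Let $F_v$ be the fraction field of $\cO^\sharp(\Omega_v^-)$. By Lemma \ref{LemIdentity}(1) it embeds in $\cH(Q_v)^\sharp$, so we get a constant term map $F_v\to K^\sharp$. For $\partial\in\Z\xi_v+\Z\theta_v$ and $f\in F_v^\times$, the constant term of $\partial f/f$ is the eigenvalue of $\partial$ on the dominant monomial of $f$. It lies in $\Z^\sharp$ by Lemma \ref{LemIdentity}(2).

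For a differential module $N$ over $F_v$ we can therefore define
\[
\tau_\partial(N)\in K^\sharp/\Z^\sharp
\]
as the constant term of the trace of the matrix of $\partial$ in any basis. It is additive in $\partial$ and in exact sequences.

\textbf{Step 2. Edges.}
The module $E^\sharp(\Omega_v^-)\otimes F_v$ has dimension $r$. It is the direct sum of the submodules $E_b$ cut out by the $\varepsilon_b$ with $b$ at $v$. It is also the direct sum of the submodules $E_{b'}$ with $b'$ at $v^-$.

By Lemma \ref{LemIdentity}(1) at $Q_v$, the $\hat u_j$ with $j\in b$ form a basis of $E_b$. They are killed by $(\xi_v-\alpha_b)^r$. Filter $E_b$ by the spans of the kernels of the powers of $\xi_v-\alpha_b$. This shows that, for the derivation $\xi_v$ alone, every simple subquotient of $E_b$ is a line spanned by an eigenvector with eigenvalue $\alpha_b$. Hence every subquotient $N$ of $E_b$ satisfies $\tau_{\xi_v}(N)=\rk(N)\alpha_b$. In the same way, every subquotient $N$ of $E_{b'}$ satisfies $\tau_{\xi_{v^-}}(N)=\rk(N)\alpha_{b'}$.

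Now apply the Jordan--H\"older theorem for both derivations. It gives a bijection between the simple constituents of $\bigoplus_bE_b$ and those of $\bigoplus_{b'}E_{b'}$, which matches isomorphic modules. Let $m_{bb'}$ be the total rank of the constituents of $E_b$ that are matched with constituents of $E_{b'}$. Then (1) holds, and \eqref{eqXi} gives
\begin{equation}\label{eqEdge}
\tau_{\theta_v}(E_b)=\sum_{b'\text{ at }v^-}m_{bb'}(\alpha_b-\alpha_{b'}),
\qquad
\tau_{\theta_v}(E_{b'})=\sum_{b\text{ at }v}m_{bb'}(\alpha_b-\alpha_{b'}).
\end{equation}

\textbf{Step 3. Vertices.}
Let $b$ be a block at $v$. Over the field $\cH(\rho)$ consider the affinoid curve
\[
\mathcal C=\{|z_v|\leq\sigma/\rho,\ \ |z_v-c|\geq\sigma\ \text{ for all }c\in C_v\}.
\]
Its boundary points are $Q_v$ and the $Q_{v'}$ for the children $v'$ of $v$. By Newton's method, $\varepsilon_b$ is represented on $\mathcal C$ by a sequence of true idempotents $\varepsilon$. Then $\varepsilon\nabla$ is a connection on the bundle $\varepsilon E$ over $\mathcal C$, with a logarithmic pole at $z_v=0$ if $v$ is a leaf. Put $u=\bigwedge_{j\in b}\varepsilon\hat u_j$, and let $\varpi$ be the meromorphic $1$-form on $\mathcal C$ which gives the induced connection on $\det(\varepsilon E)$ in the generic basis $u$.

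The number of zeros of $u$ is $O(n)$. Indeed, it is at most the number of zeros of a non-negligible coordinate of $u$. That number is determined by the dominant monomials at the boundary points, to which Lemma \ref{LemIdentity}(2) applies.

The sum of the residues of $\varpi$ at the points of $\mathcal C$ is the number of zeros of $u$, plus $\tr(\varepsilon\Res\nabla)$ if $v$ is a leaf. In the latter case $\varepsilon_b$ commutes with $\Res\nabla$ over the field $\cH(\rho)^\sharp$, because it is horizontal. So the trace is a sum of $\#b$ exponents, up to a negligible term.

Apply the residue theorem on $\mathcal C$ and take constant terms in $x$. We obtain
\[
\tau_{\theta_v}(E_b)-\sum_{v'\text{ child of }v}\tau_{\theta_{v'}}(E_b)=\beta_b\qquad\text{in }K^\sharp/\Z^\sharp,
\]
where the term for $v'$ is computed over $F_{v'}$. Substituting \eqref{eqEdge} gives \eqref{eqHarmonic}.
\end{proof}

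\subsection{End of the proof in the plane}\label{SubsecProofPlane}

\begin{proof}[Proof of Theorem \ref{TheoPlane}]
Regard the blocks as the vertices of a graph with weights $m_{bb'}$. By Proposition \ref{PropHarmonic}(1), every block is joined by a path to a block at the root. The equations \eqref{eqHarmonic} thus form a Dirichlet problem for the $\alpha_b$ away from the root, and its matrix is positive definite.

The entries of this matrix are integers. Its size and its entries are bounded in terms of $r$ and the tree, so only finitely many matrices can occur. The $\beta_b$ and the boundary values at the root lie in a fixed finite subset of $\Lambda$. By Cramer's rule there are an integer $N\geq1$ and a finite set $\Theta\subset\Lambda$, \emph{independent of $\mathfrak u$}, such that
\[
N\alpha_b\in\Theta+\Z^\sharp\qquad\text{for every block }b .
\]

Let $M$ be the restriction of $E$ to $y=0$. It is the fibre that we chose at the leaf of $\phi_0$. By Corollary \ref{CoroType} we have $M=\bigoplus x^\lambda\otimes M_\lambda$ on $A(0,\delta_R)$. Let $a$ be one of the associated numbers $a_1,\dots,a_r$. By Lemma \ref{LemFibre}(1) and (3), for every $\mathfrak u$ there is $\beta\in\Theta$ such that $Na-\beta$ is congruent modulo $p^n$ to an integer $O(n)$, for $\mathfrak u$-almost all $n$.

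Since $\mathfrak u$ is arbitrary, there is $C$ such that for \emph{all} large $n$ we have
\[
Na\equiv\beta_n+m_n\pmod{p^n},\qquad\text{with }\beta_n\in\Theta\text{ and }m_n\in\Z\cap[-Cn,Cn].
\]
Otherwise we could choose $n_1<n_2<\cdots$ such that this fails for $n=n_k$ and $C=k$, and take $\mathfrak u$ concentrated on the $n_k$.

Suppose that a pair $(\beta,\beta')$ occurs as $(\beta_n,\beta_{n+1})$ for infinitely many $n$. Then $\beta-\beta'$ is an integer or a Liouville number. It lies in $\Lambda$, so it is an integer. After increasing $C$ we may therefore assume that $\beta_n=\beta$ for all large $n$. Then $m_{n+1}\equiv m_n\pmod{p^n}$, which forces $m_n$ to be eventually constant. Hence $Na\in\beta+\Z$, and so $a\in\Lambda$.

It follows that each $M_\lambda$ has an exponent with entries in $\Lambda-\lambda$. Its differences are not Liouville, so Theorem \ref{TheoRecall}(5) shows that $M$ is $\Lambda$-regular.
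\end{proof}

\section{Logarithmic extensions}\label{SecGlobal}

We now pass from the plane to an arbitrary normal space. An \emph{arc} of a pair $U\subset X$ is a morphism $\gamma\colon\D_L\to X_L$, over some extension $L$ of $K$, such that $\gamma^{-1}(U_L)=\D_L\setminus0$.

\subsection{Regularity along arcs}

\begin{proposition}\label{PropArcs}
In the situation of Theorem \ref{TheoMain}, $\gamma^*E$ is $\Lambda$-regular for every arc $\gamma$.
\end{proposition}

\begin{proof}
After extending scalars we may assume that $L=K$. Put $o=\gamma(0)$. If $o\notin Z$, then $\gamma^*E$ is logarithmic with exponents in $\Lambda$, and we conclude by Remark \ref{RemRegular}. So suppose that $o\in Z$.

Let $m$ be the dimension of $\cO_{X,o}$. Let $\mathfrak q\subset\cO_{X,o}$ be the prime ideal of the image of $\gamma$, which is a curve germ not contained in $Z$. By prime avoidance we can choose $m-2$ elements of $\mathfrak q$ whose common zero locus has dimension $2$ and meets $Z$ only at $o$. Let $(X',o')$ be the normalization of a component of this locus containing the curve.

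After a ramified pullback, $\gamma$ lifts to an arc of $X'$, whose image is a curve germ $\Gamma$. On $X'\setminus o'$ the pullback $E'$ of $E$ is logarithmic, with exponents in $\Lambda$, along a curve $\Gamma'$ which does not contain $\Gamma$.

Choose a function $x$ vanishing at $o'$ but not on $\Gamma$. Let $y$ be a general linear combination of generators of the ideal of $\Gamma$. By the local Bertini theorem in characteristic zero \cite{Fle77}, the divisor of $y$ is reduced. It has no component in common with $\Gamma'$ or with the divisor of $x$. Hence $\pi=(x,y)$ is a finite map from $(X',o')$ to the germ of the plane, and it is \'etale over the generic point of the line $y=0$.

Let $\Delta$ be the union of $\pi(\Gamma')$ and the branch curve of $\pi$. It does not contain the line $y=0$. Away from the origin $\pi$ is flat, and logarithmic vector fields along $\Delta$ lift to logarithmic vector fields along $\pi^{-1}(\Delta)$. So $\pi_*E'$ is a logarithmic connection along $\Delta$ on a punctured polydisc. Its exponents have the form $(a+i)/k$, where $a$ is $0$ or an exponent of $E'$, $i$ is an integer and $k$ is a ramification index. They lie in $\Lambda$.

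By Theorem \ref{TheoPlane} the restriction of $\pi_*E'$ to $y=0$ is $\Lambda$-regular. The pullback of this restriction to $\Gamma\setminus o'$ has $E'|_{\Gamma\setminus o'}$ as a quotient, and we conclude by Remark \ref{RemRegular}.
\end{proof}

\subsection{From arcs to normal crossings divisors}

The next proposition follows the generization method of Kedlaya \cite[\S3.4]{Ked07} and Shiho \cite{Shi10}. Fix a set $T\subset\Lambda$ of representatives of $\Lambda/\Z$ which contains $0$.

\begin{proposition}\label{PropExtension}
Let $Y$ be a smooth rigid space, $D\subset Y$ a strict normal crossings divisor, and $E$ a connection of rank $r$ on $Y\setminus D$. Suppose that $\gamma^*E$ is $\Lambda$-regular for every arc $\gamma$. Then $E$ extends uniquely to a logarithmic connection on $(Y,D)$ with exponents in $T$.
\end{proposition}

\begin{proof}
By Kiehl's tubular neighbourhood theorem \cite[Theorem 1.18]{Kie67}, $Y$ is admissibly covered by affinoids $V\times\D^m$ on which $D=\{x_1\cdots x_m=0\}$.

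We first show that a horizontal map between two logarithmic connections with exponents in $T$, defined outside $D$, extends across $D$. Restrict to a disc transversal to $D$ at a smooth point, over any extension of $K$. By Theorem \ref{TheoRecall}(6), near the origin each of the two bundles is spanned by the generalized eigenvectors of $\xi$ with eigenvalues in $T$. The map preserves these. So its Laurent coefficients of negative degree in any $x_i$ vanish at every point, and the map extends. This proves uniqueness, and shows that existence is a local question.

Let $Y=V\times\D^m$. We argue by induction on $m$, the case $m=0$ being trivial. Put $x=x_1$ and $V'=V\times(\D\setminus0)^{m-1}$. By induction $E$ has a logarithmic extension over the affinoid $\{|x|=1\}$. So there is $B$ with $|\xi|_{(\eta,1)}\leq B$ for all $\eta\in V'$.

Each fibre $E_\eta$ is $\Lambda$-regular, so $|\xi|_{(\eta,\rho)}$ is bounded as $\rho\to0$. By convexity it is $\leq B$ for all $\rho$. By Corollary \ref{CoroUniform} there is $\delta>0$, independent of $\eta$, such that after scalar extension every $E_\eta$ has a constant matrix on $A(0,\delta)$. By shearing, we can take its eigenvalues in $T$.

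Let $V''\subset V'$ be an affinoid subdomain. Let $S\subset T$ be the finite set of eigenvalues which occur at its Shilov points, and put
\[
\mathcal M=\bigoplus_{a\in S}\ker(\xi-a)^r\subset E(V''\times A(0,\delta)).
\]
Let $f$ be a section of $E$ on $V''\times A(0,\delta)$. On each Shilov fibre it is a convergent sum $\sum_{a\in S+\Z}f_a$ of generalized eigenvectors, and $f_a=\lim_n\one_{a,n}(\xi)f$. By Lemma \ref{LemCalculus} and the maximum principle, these limits and this sum converge on $V''\times A(0,\delta)$. Each $f_a$ lies in $x^k\mathcal M$ for some integer $k$. Hence $\mathcal M$ generates $E$.

Choose $x_0\in K$ with $0<|x_0|<\delta$. The evaluation map $\mathcal M\to E(V''\times\{x_0\})$ is surjective by what we just proved. It is injective because it is so on the Shilov fibres. Therefore $\mathcal M$ is projective of rank $r$, and $\mathcal M\otimes\cO\to E$ is an isomorphism.

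These isomorphisms glue. On $V'\times A(0,\delta)$ they identify $E$ with the pullback of the connection $E|_{x=x_0}$, with $\xi$ acting through a horizontal endomorphism whose eigenvalues lie in $T$. By induction $E|_{x=x_0}$ extends logarithmically to $V\times\D^{m-1}$, and the endomorphism extends by the first part of the proof. This gives the required extension on $|x|<\delta$. The induction hypothesis also gives one on $|x|\geq|x_0|$, and the two glue by uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoMain}]
An arc of $Y\setminus D\subset Y$ maps to an arc of $U\subset X$. So the theorem follows from Propositions \ref{PropArcs} and \ref{PropExtension}.
\end{proof}

\subsection{Coherence and algebraicity}

\begin{proof}[Proof of Corollary \ref{CoroLocal}]
The last assertion is Theorem \ref{TheoMain} with $D_0=\emptyset$ and $\Lambda=\Q$. For coherence we may assume that $X$ is affinoid. By \cite{Tem08} there is a log resolution $f\colon Y\to X$ which is an isomorphism over $U$. Let $\overline E$ be the logarithmic extension of $E$ to $Y$. Then $f_*\overline E$ is coherent, and its double dual $\mathcal F$ restricts to $E$ on $U$.

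Functions on a normal rigid space extend across analytic subsets of codimension $\geq2$, see \cite{Lut74}. The sheaf $\mathcal F$ is locally the kernel of a map of free modules, so its sections extend as well. Hence $j_*E=\mathcal F$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CoroGlobal}]
Let $X\supset U$ be the given compactification, and let $Y\to X$ be a log resolution which is an isomorphism over $U$. By Theorem \ref{TheoMain}, a connection on $U^{\an}$ extends to a logarithmic connection on $Y^{\an}$. Such an object is a vector bundle together with an $\cO$-linear splitting of its logarithmic jet sequence. By rigid GAGA it is algebraic. So every connection on $U^{\an}$ is the analytification of a regular connection on $U$.

A vector bundle on $U$ extends to a reflexive sheaf on $X$. By the extension property used above and by GAGA, it has the same algebraic and analytic sections over $U$. Thus analytification is fully faithful. It follows that it is an equivalence and that every connection on $U$ is regular. The last assertion is then Deligne's theorem \cite{Del70}.
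\end{proof}

\begin{remark}
The first paragraph of this proof also applies when $D_0$ is not empty. Let $U$ be any smooth variety over $K$. Suppose that an analytic connection on $U$ is logarithmic, with exponents in $\Lambda$, along a dense Zariski open subset of each boundary divisor of one normal compactification. Then it is the analytification of a regular algebraic connection.
\end{remark}

\end{document}
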